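\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]
\newcommand{\p}{\partial}
\newcommand{\tp}{\bar\partial}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Dx}{\mathrm{D}_{x'}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\varOmega}
\newcommand{\Si}{\varSigma}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bA}{\bm{A}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\nc}{\mathrm{nc}}
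\newcommand{\tU}{\widetilde U}
\newcommand{\ul}[1]{[\![#1]\!]}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\step}[1]{\medskip\noindent{\bf $\bullet$ #1}\quad}

\begin{document}
\title{\bf Optimal Sobolev Regularity for the Free-Boundary Ideal Compressible Magnetohydrodynamic Equations with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the three-dimensional free-boundary ideal compressible magnetohydrodynamic equations with surface tension have a unique local solution for compatible data in $H^m$, for every integer $m\ge3$. The interface and the tangential derivatives lose no regularity. The solution belongs to $H^{(2m+1)/3}$ and, if $m\ge5$, to $H^s$ for all $s<2m/3+1/2$. Conversely, for every $m\geq3$ there are arbitrarily small data whose solution belongs to no $H^s$ with $s>2m/3+1/2$ on any time interval. The estimates rest on the fact that two normal derivatives cost three tangential derivatives, rather than the four allowed by the anisotropic spaces $H_*^m$. The counterexample is built from slow magnetosonic waves.
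\end{abstract}

{\small
\noindent{\bf Keywords}: Free boundary problem, Ideal compressible magnetohydrodynamics, Surface tension, Characteristic boundary, Loss of regularity

\smallskip
\noindent{\bf Mathematics Subject Classification}: 35L50, 35R35, 76N10, 76W05

\tableofcontents}

\section{Introduction}

We study an inviscid, compressible, perfectly conducting liquid whose boundary is free and carries surface tension. The liquid fills $\Om(t):=\{x\in\R^3:x_1>\varphi(t,x')\}$, where $x':=(x_2,x_3)$. Its density $\rho$, velocity $v$, magnetic field $H$, and entropy $S$ obey
\begin{subequations}\label{FBP}
\begin{alignat}{2}
&(\p_t+v\cdot\nabla)\rho+\rho\nabla\cdot v=0,\qquad(\p_t+v\cdot\nabla)S=0&\quad&\text{in }\Om(t),\\
&\rho(\p_t+v\cdot\nabla)v-(H\cdot\nabla)H+\nabla q=0&&\text{in }\Om(t),\\
&(\p_t+v\cdot\nabla)H-(H\cdot\nabla)v+H\nabla\cdot v=0,\qquad\nabla\cdot H=0&&\text{in }\Om(t),\\
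&\p_t\varphi=v\cdot N,\qquad q=\fs\,\Dx\cdot\mathfrak f(\Dx\varphi),\qquad H\cdot N=0&&\text{on }\p\Om(t).
\end{alignat}
\end{subequations}
Here $q=p+\frac12|H|^2$ is the total pressure, $\fs>0$ is the coefficient of surface tension, $\Dx:=(\p_2,\p_3)$, $N:=(1,-\Dx\varphi)$, and $\mathfrak f(\xi):=\xi/\sqrt{1+|\xi|^2}$. The density is a smooth function of $(p,S)$. The state $U:=(q,v,H,S)$ ranges over the open set $\mathcal O:=\{\rho_*<\rho<\rho^*\}$, with $\rho_*>0$, on which the sound speed $a:=(\p p/\p\rho)^{1/2}$ is smooth and positive.

The free surface is characteristic, and normal derivatives may be lost there. {\sc Ohno--Shirota} \cite{OS} showed that a linearized problem with a perfectly conducting wall is ill-posed in $H^m$ for $m\ge2$. The nonlinear theory has therefore been developed in the spaces $H_*^m\subset H^{\lfloor m/2\rfloor}$ of {\sc Chen} \cite{Chen}, in which one normal derivative counts as two tangential ones. For the wall problem we refer to {\sc Yanagisawa--Matsumura} \cite{YM} and to {\sc Secchi} \cite{S02,S24}, who obtains solutions in a space $H^m_{**}\subset H^{\lfloor(m+1)/2\rfloor}$ from data in $H^m$ with $m\ge6$.

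For the problem \eqref{FBP}, {\sc Trakhinin--Wang} \cite{TW} constructed by Nash--Moser iteration a solution in $H^{\lfloor(m-9)/2\rfloor}$ from data in $H^{m+3/2}$ with $m\ge20$, and asked whether the loss of regularity can be avoided. Estimates without loss in the scale $H_*^m$, starting from $m=8$, were later proved by {\sc Lindblad--Zhang} \cite{LZ} for $\fs=0$ under the Rayleigh--Taylor sign condition. {\sc Zhang} \cite{Z} solved the two-phase problem with surface tension in spaces of the same type without Nash--Moser iteration. In the usual Sobolev scale these free-boundary results retain at most about half of the derivatives of the data. For $H\equiv0$, see {\sc Coutand--Hole--Shkoller} \cite{CHS} and the $H^3$ {\it a priori} estimates of {\sc Disconzi--Kukavica} \cite{DK}. Our aim is to solve \eqref{FBP} for data in $H^3$ and to determine how much regularity is really lost.

The equations form a symmetric hyperbolic system $A_0\p_tU+\sum_iA_i\p_iU=0$ with $A_i=v_iA_0+H_iB+E_i$. For $V=(V_q,V_v,V_H,V_S)$ the symmetric matrices are given by
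\begin{gather*}
A_0(U)V\cdot V=\frac{(V_q-H\cdot V_H)^2}{\rho a^2}+\rho|V_v|^2+|V_H|^2+V_S^2,\\
BV\cdot V=-2V_v\cdot V_H,\qquad E_iV\cdot V=2V_qV_{v_i}.
\end{gather*}
We replace $U$ by $U(t,x_1+\varphi,x')$, which is defined in $\Om:=\{x_1>0\}$ with boundary $\Si$, and put
\begin{gather*}
w:=v\cdot N,\qquad u:=(w-\p_t\varphi,v_2,v_3),\qquad h:=(H\cdot N,H_2,H_3),\\
D_t:=\p_t+u\cdot\nabla,\qquad\nabla^\varphi:=(\p_1,\ \Dx-\Dx\varphi\,\p_1).
\end{gather*}
The problem becomes
\begin{subequations}\label{NP}
\begin{alignat}{2}
&LU:=A_0D_tU+B(h\cdot\nabla)U+\textstyle\sum_iE_i\p_i^\varphi U=0&\quad&\text{in }\Om_T:=(0,T)\times\Om,\label{NPa}\\
&\p_t\varphi=w,\qquad q=\fs\,\Dx\cdot\mathfrak f(\Dx\varphi)&&\text{on }\Si_T:=(0,T)\times\Si,\label{NPb}\\
&\nabla\cdot h=0,\qquad h_1|_{\Si}=0,\label{NPc}\\
&(U,\varphi)|_{t=0}=(U_0,\varphi_0).
\end{alignat}
\end{subequations}
We fix a constant equilibrium $\bar U\in\mathcal O$ and write $\tU:=U-\bar U$. The boundary conditions force $\bar q=\bar v_1=\bar H_1=0$, and by Galilean invariance we take $\bar v=0$. All constants may depend on $\bar U$, $\fs$, and the equation of state.

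For $\tU_0\in H^m(\Om)$ and $\varphi_0\in H^{m+3/2}(\R^2)$, the equations \eqref{NPa} and $\p_t\varphi=w$ determine recursively the formal time derivatives $U_{(j)}\in H^{m-j}(\Om)$ and $\varphi_{(j)}$ at $t=0$ for $j\le m$.

\begin{definition}
Let $m\ge3$ be an integer. The data are {\rm admissible of order $m$} if $U_0$ takes values in a compact subset of $\mathcal O$, the constraints \eqref{NPc} hold,
\[
M_m:=\|\tU_0\|_{H^m(\Om)}+\sum_{j=0}^{m-1}\|\varphi_{(j)}\|_{H^{m+3/2-j}(\R^2)}+\|\varphi_{(m)}\|_{H^1(\R^2)}<\infty,
\]
and the second condition in \eqref{NPb}, differentiated $j$ times in $t$, holds at $t=0$ for $0\le j\le m-1$.
\end{definition}

The data in \cite[Theorem 1.1]{TW} are admissible of order $m$. Let $\sigma(x_1)$ be smooth and nondecreasing, with $\sigma=x_1$ on $[0,\frac12]$ and $\sigma=1$ on $[1,\infty)$. Let $\D^\alpha:=\p_t^{\alpha_0}\p_1^{\alpha_1}\p_2^{\alpha_2}\p_3^{\alpha_3}$.

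\begin{theorem}\label{thm:main}
Let $m\ge3$, and let the data be admissible of order $m$, with $U_0$ valued in a compact set $\cK\subset\mathcal O$. Then there are $T>0$, depending only on $M_3$ and $\cK$, and a solution of \eqref{NP} such that, on $[0,T]$,
\begin{multline}\label{main}
\|\tU\|_{L^2(\Om)}+\sum_{1\le|\alpha|\le m}\|\sigma^{(\alpha_1-1)_+/3}\D^\alpha U\|_{L^2(\Om)}\\
+\sum_{j=0}^{m-1}\|\p_t^j\varphi\|_{H^{m+3/2-j}}+\|\p_t^m\varphi\|_{H^1}\le C(M_m,\cK).
\end{multline}
It is the only solution with values in a compact subset of $\mathcal O$ for which the left side with $m=3$ is bounded. Moreover, $U$ is Lipschitz continuous and
\[
\tU\in L^\infty(0,T;H^s(\Om))\cap H^s(\Om_T)
\]
for $s=\frac{2m+1}3$ and, if $m\ge5$, for every $s<\frac{2m}3+\frac12$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $m\ge3$ and $\bar H\ne0$. There are data, admissible of order $m$, with $\varphi_0=0$ and $M_m$ arbitrarily small, whose solution satisfies
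\[
\tU\notin L^2(0,T';H^s(\Om))\qquad\text{for all }0<T'\le T\text{ and all }s>\tfrac{2m}3+\tfrac12 .
\]
\end{theorem}

Thus the loss can be avoided for the interface and the tangential derivatives, but not in $H^m$. The critical exponent is $2m/3+1/2$ for $m\ge5$, and the best integer exponent is $\lfloor(2m+1)/3\rfloor$ for every $m\ge3$. We do not decide whether the critical exponent is attained, and for $m=3,4$ a gap of $1/6$ remains among fractional exponents. The condition $m\geq3$ is the classical one for the Cauchy problem, which is ill-posed in $H^2(\R^3)$ by {\sc An--Chen--Yin} \cite{ACY}.

The main observation is the following. The normal derivatives of $w$ and $h_1$ are tangential derivatives of $U$. To leading order, $\p_1q$ contains tangential derivatives of $(q,w,h_1)$ only. Hence $q$ gains {\it two} normal derivatives. The flux $\p_1^jq\,\p_1^jw$ in a weighted energy identity then gains three, and this allows the weight $\sigma^{1/3}$ for each normal derivative. The first normal derivative needs no weight, because surface tension makes $N\cdot\nabla^\varphi q$ regular on $\Si$. This last step adapts the use of the identity $\p_1q=0$ at a wall in \cite{S02,S24}, where the better regularity of the noncharacteristic variables is also exploited. The tangential estimates use the good unknown of {\sc Alinhac} \cite{A} and the boundary energy of \cite{TW}.

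The ratio $3:2$ comes from the slow magnetosonic wave. For $\bar H$ parallel to the $x_2$-axis and $|\xi_1|\gg|\xi'|$, its frequency is approximately $c_1\xi_2+c_2\xi_2^3/\xi_1^2$. Such waves are emitted from the boundary and disperse as long as $|\xi_1|\ll|\xi_2|^{3/2}$.

Section \ref{sec:est} contains the {\it a priori} estimates. In Section \ref{sec:proof} we construct smooth solutions, starting from \cite{TW}, and deduce Theorem \ref{thm:main} by approximation. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

\section{Energy Estimates in Weighted Spaces}\label{sec:est}

In this section we estimate {\it smooth} solutions of \eqref{NP}, meaning those with $(\tU,\varphi)\in H^\infty$ and with values in a compact subset of $\mathcal O$.

\subsection{Main Theorem for Smooth Solutions}

As in \cite{TW}, set $W:=(q,w,v_2,v_3,H,S)$, so that $U=J(\Dx\varphi)W$. We split $W$ into $W_\nc:=(q,w)$ and the remaining six components $W_{\rm c}$. Since $\nabla^\varphi\cdot v=\p_1w+\Dx\cdot v'$ with $v':=(v_2,v_3)$, the equations $J^{\mathsf T}LU=0$ read
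\begin{equation}\label{Weq}
\bL W:=\sum_{i=0}^3\bA_i\p_iW+E_1\p_1W=G,\qquad\p_0:=\p_t.
\end{equation}
The symmetric matrices $\bA_0=J^{\mathsf T}A_0J$, $\bA_2$, $\bA_3$ are smooth functions of $(W,\Dx\varphi)$. The matrix $\bA_1=u_1\bA_0+h_1J^{\mathsf T}BJ$ vanishes on $\Si$. The source $G$ is a sum of terms $c(W,\Dx\varphi)\,v_i\,\p_k\p_i\varphi$ with $i\in\{2,3\}$ and $k\in\{0,2,3\}$.

\step{Notation.}
\begin{itemize}
\item[(i)] $\|\cdot\|$ is the norm of $L^2(\Om)$ at a fixed time, $\D:=(\p_t,\nabla)$, and $\tp:=(\p_t,\p_2,\p_3)$. A multi-index $\alpha$ is {\it tangential} if $\alpha_1=0$ and {\it horizontal} if $\alpha_0=\alpha_1=0$. The unit multi-indices are $e_0,\dots,e_3$.
\item[(ii)] For a parameter $\kappa\in[0,\frac16)$ let $\omega_0:=1$ and $\omega_j:=\sigma^{j/3-\kappa}$ for $j\ge1$. Then
\begin{equation}\label{weights}
\omega_{i+j}\le\omega_i\omega_j,\qquad\sigma^{1/3}\omega_j\le\omega_{j+1}\le\omega_j.
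\end{equation}
We put $Y^\alpha:=\omega_{\alpha_1}\D^\alpha$ and $\|F\|_n^2:=\sum_{|\alpha|\le n}\|Y^\alpha F\|^2$. Constants may depend on $\kappa$.
\item[(iii)] $\ul F_n$ is the supremum of the same norm over the slabs $\{i<x_1<i+1\}$, $i=0,1,\dots$. For a function of $(t,x')$ it equals $|F|_n:=(\sum_{|\alpha|\le n}\|\D^\alpha F\|^2_{L^2(\R^2)})^{1/2}$. In products on $\Om$, one factor will be square integrable in $x_1$ and the others are measured slab by slab.
\item[(iv)] $X_m^2:=\|W-\bar U\|^2+\|\D W\|_{m-1}^2+|(\varphi,\Dx\varphi)|_m^2$, and $n_*:=\max\{2,n-1\}$.
\end{itemize}

\begin{theorem}\label{thm:apriori}
Let $(U,\varphi)$ be a smooth solution on $[0,T]$ with $U_0$ valued in $\cK$. There is $T_0=T_0(M_3,\cK)>0$ such that, if $T\le T_0$, then $U$ stays in a compact subset of $\mathcal O$ depending only on $\cK$, and
\begin{alignat*}{2}
\sup_{[0,T]}X_m&\le C(M_m,\cK)&\quad&\text{if }\kappa=0,\ m\ge3,\\
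\sup_{[0,T]}X_m&\le C(M_m,\cK,T)&&\text{if }0<\kappa<\tfrac16,\ m\ge5.
\end{alignat*}
\end{theorem}

\subsection{Calculus Inequalities}

We use Hardy's inequality in the form
\begin{equation}\label{hardy}
\|\sigma^{p-1}f\|\lesssim\|\sigma^p\p_1f\|+\|f\|_{L^2(x_1>1/2)}\qquad(p>\tfrac12).
\end{equation}
Since $\kappa<\frac16$, it applies with $\sigma^p=\omega_j$ for all $j\ge2$. The next two lemmas hold in $\Om$ and in each slab.

\begin{lemma}\label{lem:emb}
For $n\ge1$ and $2\le p\le\frac92$,
\begin{gather}
\|F\|_{H^{2n/3+\kappa}(\R_+;L^2_{x'})}+\|F\|_{H^{n-3/4}(\Si)}\lesssim\|F\|_n,\qquad\|Y^\alpha F\|_{L^p}\lesssim\|F\|_{|\alpha|+1},\label{emb1}\\
\|F\|_{L^\infty}+\|\p_1F\|\lesssim\|F\|^{1/8}\|F\|_2^{7/8},\qquad\|\p_1F\|_{L^2_{x_1}L^4_{x'}}\lesssim\|F\|_2.\label{emb2}
\end{gather}
Also $\|\p_1F\|_{n-1}\lesssim\|F\|_{n+1}$, and $\|F\|_n$ is bounded by the norm $\|F\|_{n+1}$ taken with $\kappa=0$.
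\end{lemma}

\begin{proof}
The last sentence follows from \eqref{hardy}. For the first bound write $n/3-\kappa=k+b$ with $k$ an integer and $0\le b<1$. By \eqref{hardy} it suffices to show that $f\in L^2$ and $\sigma^bf'\in L^2$ imply $f\in H^{1-b}(\R_+)$ when $b>0$. For $f_\tau(x):=f(\max\{x,\tau\})$, Hardy's inequality on $(0,\tau)$ gives
\[
\|f-f_\tau\|^2+\tau^2\|f_\tau'\|^2\le4\int_0^\infty\min\{x,\tau\}^2|f'|^2\dd x.
\]
Integration against $\tau^{2b-3}\dd\tau$ over $(0,1)$ yields $f\in(L^2,H^1)_{1-b,2}=H^{1-b}$.

Hence an extension of $F$ to $\R^3$ satisfies $\|\varLambda^n\widehat F\|_{L^2}\lesssim\|F\|_n$, where $\varLambda:=1+|\xi_1|^{2/3}+|\xi'|$. This uses only spatial derivatives and the weights with $\kappa=0$. The set $\{\varLambda\le R\}$ has measure $O(R^{7/2})$. Moreover, $\int\varLambda^{-2n}\dd\xi_1\lesssim\langle\xi'\rangle^{3/2-2n}$ and $|\xi_1|\langle\xi'\rangle^{1/2}\le\varLambda^2$. These facts give the trace bound and \eqref{emb2}. The Hausdorff--Young inequality gives the $L^p$ bound for $\alpha=0$, because $\frac72(\frac12-\frac29)<1$. Finally, by \eqref{weights} and \eqref{hardy}, $g=Y^\alpha F$ satisfies $\|(g,\Dx g,\sigma^{1/3}\p_1g)\|\lesssim\|F\|_{|\alpha|+1}$, so the same bound applies to $g$.
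\end{proof}

\begin{lemma}\label{lem:prod}
Let $n\ge2$ and $|\mu|+|\nu|\le n$. Then
\begin{equation}\label{prod}
\|Y^\mu f\,Y^\nu F\|\lesssim\ul f_{n_*}\|F\|_n+\ul f_n\|F\|_{n_*}.
\end{equation}
For $l\le n$, $\|fF\|_l$ is bounded by both $C\ul f_n\|F\|_l$ and $C\ul f_l\|F\|_n$. If $f|_\Si=0$ and $\mu\ne0$, then
\begin{equation}\label{transport}
\|\omega_{\mu_1+\nu_1}\D^\mu f\,\D^\nu\p_1F\|\lesssim
\begin{cases}\ul{(f,\nabla f)}_2\,\|F\|_{|\nu|+1}&\text{if }|\mu|=1,\\
\ul{(f,\nabla f)}_{|\mu|}\,\|F\|_{|\nu|+2}&\text{if }|\mu|\ge2.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{prod}, put an undifferentiated factor in $L^\infty$. If both factors are differentiated, put both in $L^4$ and note that $\min\{|\mu|,|\nu|\}+1\le n_*$. The bounds for $fF$ follow in the same way from Leibniz's rule and \eqref{weights}.

If $\mu_1\ge1$, the function in \eqref{transport} is bounded by $|Y^{\mu-e_1}\p_1f|\,|Y^{\nu+e_1}F|$, and we argue as before. If $\mu_1=0$, it is bounded by $|\sigma^{-1/3}g|\,|Y^{\nu+e_1}F|$, where $g:=\D^\mu f$ vanishes on $\Si$. For $|\mu|=1$, \eqref{emb1} gives $g\in W^{1,9/2}\subset C^{1/3}$ on each slab, so $\sigma^{-1/3}g$ is bounded. For $|\mu|\ge2$ we have on each slab
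\[
\|\sigma^{-1/3}g\|_{L^{18/5}}\le\|g/\sigma\|_{L^2}^{1/3}\|g\|_{L^6}^{2/3}\lesssim\|g\|_{H^1},
\]
and we put $Y^{\nu+e_1}F$ in $L^{9/2}$. This suffices because $\frac5{18}+\frac29=\frac12$.
\end{proof}

\begin{lemma}\label{lem:int}
For functions on $\R_+$, integers $0<i<k$, and $\lambda\ge1$,
\[
\lambda^{k-i}\|\omega_if^{(i)}\|\lesssim\|\omega_kf^{(k)}\|+\lambda^{k-3\kappa}\|f\|_{H^{3\kappa}}.
\]
\end{lemma}

\begin{proof}
Divide $(\lambda^{-3/2},\infty)$ into intervals $I$ on which $\sigma$ is comparable to a constant $\sigma_I$ and $|I|\approx\sigma_I^{1/3}/\lambda$. If $f_I$ is the mean of $f$ over $I$, then
\[
|I|^i\|f^{(i)}\|_{L^2(I)}\lesssim|I|^k\|f^{(k)}\|_{L^2(I)}+\|f-f_I\|_{L^2(I)}.
\]
The last term is at most $C|I|^{3\kappa}$ times the Gagliardo seminorm of $f$ in $H^{3\kappa}(I)$, or the $L^2$ norm if $\kappa=0$. Multiply by $\lambda^k\sigma_I^{-\kappa}$, square, and sum. The interval $(0,\lambda^{-3/2})$ is treated by rescaling the inequality
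$\|x^{i/3-\kappa}f^{(i)}\|\lesssim\|x^{k/3-\kappa}f^{(k)}\|+\|f-f_I\|$ on $I=(0,1)$, which follows from \eqref{hardy}.
\end{proof}

\subsection{$L^2$ Estimate for the Linearized Problem}

Let $L$ be the operator \eqref{NPa} associated with a solution $(U,\varphi)$. Consider
\begin{equation}\label{LP}
LV=f\ \text{ in }\Om_T,\qquad
\left\{\begin{aligned}V_v\cdot N&=(\p_t+\mathfrak b\cdot\Dx)\psi+g,\\
V_q&=\fs\,\Dx\cdot(\fa\Dx\psi+r)-\mathfrak c\psi\end{aligned}\right.\ \text{ on }\Si_T,
\end{equation}
where $\fa$ is symmetric and uniformly positive definite. No sign is imposed on $\mathfrak c$. We assume that $V$, $\tp V$, $\sigma\p_1V$, and $\p_1(V_q,V_v\cdot N)$ belong to $L^2(\Om_T)$, and that $\psi\in H^2(\Si_T)$.

\begin{lemma}\label{lem:lin}
Suppose that $A_0^{\pm1}$, $\fa^{\pm1}$, and $\mathfrak c$ are bounded by $K_0$, and that
$\|(U,\tp\varphi,\fa,\mathfrak b)\|_{W^{1,\infty}}+\sup_t|\p_t\mathfrak c|_0\le K$. There is a quadratic functional $\mathsf E$, equivalent to $\|V\|^2+\|\psi\|_{H^1}^2+|r|_0^2$ with constants depending only on $K_0$, such that
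\[
\ddt\mathsf E\le C(K_0,K)\big(\mathsf E+\|f\|^2+\|g\|_{H^1(\R^2)}^2+|r|_1^2\big).
\]
\end{lemma}

\begin{proof}
Since $u_1=h_1=0$ on $\Si$,
\begin{equation}\label{flux}
\ddt\int_\Om A_0V\cdot V=2\int_\Si V_q\,V_v\cdot N+O(\|V\|^2+\|f\|^2).
\end{equation}
Insert the boundary conditions and integrate by parts, using $|\int\p_t\mathfrak c\,\psi^2|\le K\|\psi\|_{L^4}^2$. We find that the derivative of
\[
\mathsf E_0:=\int_\Om A_0V\cdot V+\int_\Si\big(\fs\,\fa\Dx\psi\cdot\Dx\psi+2\fs\,r\cdot\Dx\psi+\mathfrak c\psi^2\big)
\]
is $O(\|V\|^2+\|\psi\|_{H^1}^2+\|f\|^2+\|g\|_{H^1}^2+|r|_1^2)$.

To control $\psi$ itself, write the first row of $LV=f$ as $\ell\cdot D_tV+\p_1(V_v\cdot N)+\Dx\cdot V_v'=f_q$, where $\ell$ is the first row of $A_0$. Multiply it by $\chi_\eta:=(1-x_1/\eta)_+$ and integrate in $x_1$. The function $z:=\psi-\int_0^\infty\chi_\eta\,\ell\cdot V\dd x_1$ then satisfies
\[
\|\p_tz\|_{H^{-1}(\R^2)}\le C(K_0,K,\eta)\big(\|V\|+\|f\|+\|\psi\|_{H^1}+|g|_0\big).
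\]
For every $\epsilon>0$,
\[
|\psi|_0^2\le\epsilon|\Dx\psi|_0^2+C(\epsilon)\|\psi\|_{H^{-1}}^2\le\epsilon|\Dx\psi|_0^2+C(\epsilon,K_0)\big(\|z\|_{H^{-1}}^2+\eta\|V\|^2\big).
\]
Choose $\epsilon$ small, then $\eta$ small, and then $C_0$ large, all in terms of $K_0$. The functional $\mathsf E:=\mathsf E_0+C_0(|r|_0^2+\|z\|_{H^{-1}}^2)$ has the required properties.
\end{proof}

Let $\cN'$ be the linearization of $\cN(W,\varphi):=\bL W-G$ at a solution. For a variation $(\varXi,\psi)$ of $(W,\varphi)$, the good unknown is
\begin{equation}\label{good}
V[\varXi,\psi]:=J\varXi+(0,v'\cdot\Dx\psi,0,\dots,0)^{\mathsf T}-\psi\,\p_1U.
\end{equation}
The first two terms form the variation of $U$. Since $LU=0$, Alinhac's identity \cite{A} (see \cite[\S2.1]{TW}) becomes
\begin{equation}\label{alinhac}
\cN'(\varXi,\psi)=J^{\mathsf T}(L+\mathcal C)V[\varXi,\psi],
\end{equation}
where the matrix $\mathcal C$ is linear in $\D U$, with coefficients smooth in $(U,\tp\varphi)$. Furthermore,
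\begin{equation}\label{goodtrace}
V_q=\varXi_q-\psi\,\p_1q,\qquad V_v\cdot N=\varXi_w+v'\cdot\Dx\psi-\psi\,\p_1w.
\end{equation}

\subsection{High-Order Energy Estimates}\label{sec:high}

Fix $m\ge3$ and put $n:=m-1$ and $X:=X_m$. We write $F\prec F'$ if $F\le CF'$, where $C$ depends only on $X_{\max\{3,m-1\}}$ and on a compact set containing the values of $U$.

A {\it coefficient}, always denoted by $c$, is a smooth function of $(W,\Dx\varphi)$. Apply Lemma \ref{lem:prod} to $\D c=c'\,\D(W,\Dx\varphi)$ and use induction on the order. This gives $\ul{\D c}_{n_*}\prec1$ and $\ul{\D c}_n\prec X$. It also gives $\|cF\|_l\prec\|F\|_l$ for $l\le n$ and $\|\D U\|_n\prec X$. For $f=cu_1$ or $f=ch_1$ we get $\ul{(f,\nabla f)}_{n_*}\prec1$ and $\ul{(f,\nabla f)}_n\prec X$. Only the spatial gradient of $f$ occurs here, so $\p_t^{m+1}\varphi$ is not needed.

A {\it tangential operator}, always denoted by $\cT$, is a sum of terms $c\,\tp$, $cu_1\p_1$, and $ch_1\p_1$. Examples are $D_t$, $h\cdot\nabla$, and $\bL-E_1\p_1$. Lemma \ref{lem:prod} and the bound $|u_1|+|h_1|\prec\sigma$ yield, for $1\le l\le n$ and $|\alpha|\le n$,
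\begin{equation}\label{comm}
\|\cT F\|_{l-1}\prec\|F\|_l,\qquad\|\omega_{\alpha_1}[\D^\alpha,\cT]F\|\prec\|F\|_n+X\|F\|_{n_*}.
\end{equation}

\begin{lemma}\label{lem:source}
Let $1\le|\alpha|\le m$. If $\alpha_1\ge1$, then $\|\omega_{\alpha_1-1}\bL\D^\alpha W\|\prec X$. If $\alpha_1=0$, then $\|\cN'(\D^\alpha W,\D^\alpha\varphi)\|\prec X$.
\end{lemma}

\begin{proof}
For $\alpha=\gamma+e_1$ we have
\begin{equation}\label{src1}
\bL\D^\alpha W=\D^\gamma\Big(\p_1G-\sum_i\p_1\bA_i\,\p_iW\Big)-[\D^\gamma,\bL]\p_1W,
\end{equation}
and \eqref{prod} and \eqref{comm} apply. Now let $\alpha=\gamma+e_i$ be tangential. Since $\cN'(\p_iW,\p_i\varphi)=0$,
\begin{equation}\label{src2}
\cN'(\D^\alpha W,\D^\alpha\varphi)=-[\D^\gamma,\cN'](\p_iW,\p_i\varphi).
\end{equation}
By \eqref{Weq},
\begin{equation}\label{Nprime}
\cN'(\varXi,\psi)=\bL\varXi+C_1\varXi+C_2\tp\psi+C_3\tp\Dx\psi,
\end{equation}
where $C_3=cv'$ and $\ul{C_1}_n+\|(C_2,\D C_3)\|_n\prec X$. The same norms of order $n_*$ are $\prec1$. The commutators with $\bL$, $C_1$, and $C_3$ are covered by \eqref{comm} and \eqref{prod}. The commutator with $C_2$ consists of terms $\D^\mu C_2\,\D^\nu\tp^2\varphi$ with $\mu\ne0$ and $|\mu|+|\nu|\le n$. If $\nu=0$, use $\|\tp^2\varphi\|_{L^\infty}\lesssim X_3$. Otherwise put both factors in $L^4$ to get the bound $\|C_2\|_{|\mu|+1}X_{|\nu|+2}\prec X$.
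\end{proof}

The next lemma is responsible for the exponent $1/3$.

\begin{lemma}\label{lem:gain}
With $\zeta:=\p_1(q,w,h_1)$ we have $\|\D\zeta\|_{m-2}+\|\p_1^3q\|_{m-3}\prec X$.
\end{lemma}

\begin{proof}
Put $\mathsf k:=\Dx\varphi/|N|^2$ and $\p_N:=\p_1-\mathsf k\cdot\Dx=|N|^{-2}N\cdot\nabla^\varphi$. The continuity equation, the constraint, and the normal component of the momentum equation give
\begin{gather}
\p_1w=-\Dx\cdot v'-D_t\log\rho,\qquad\p_1h_1=-\Dx\cdot H',\label{id1}\\
\p_Nq=|N|^{-2}\big(N\cdot(h\cdot\nabla)H-\rho N\cdot D_tv\big).\label{id2}
\end{gather}
Thus $\zeta=\cT U$ and $\D\zeta=\cT\D U+[\D,\cT]U$. The first bound follows from \eqref{comm} and Lemma \ref{lem:prod}.

Next apply $\p_1$ to \eqref{id2}. Since $\p_1N=0$,
\[
N\cdot D_t\p_1v=D_t\p_1w-D_tN\cdot\p_1v,\qquad N\cdot(h\cdot\nabla)\p_1H=(h\cdot\nabla)\p_1h_1-(h\cdot\nabla)N\cdot\p_1H.
\]
Therefore $\p_1^2q=\cT\zeta+P$, where $P$ is a sum of products of coefficients, $u_1$, $\D U$, and $\tp\Dx\varphi$, so that $\|P\|_{m-1}\prec X$. In $\p_1^3q=\cT\p_1\zeta+[\p_1,\cT]\zeta+\p_1P$, the three terms are bounded by \eqref{comm}, Lemma \ref{lem:prod}, and Lemma \ref{lem:emb}, respectively.
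\end{proof}

Let $\fa:=\mathfrak f'(\Dx\varphi)$. For tangential $\beta=\gamma+e_i$ with $|\beta|\leq m$, \eqref{NPb} gives on $\Si$
\begin{equation}\label{bc}
\D^\beta w=\p_t\D^\beta\varphi,\qquad\D^\beta q=\fs\,\Dx\cdot(\fa\Dx\D^\beta\varphi+r^\beta),\qquad r^\beta:=[\D^\gamma,\fa]\Dx\p_i\varphi.
\end{equation}
By \eqref{prod}, $|r^\beta|_{m+1-|\beta|}\prec X$.

\begin{lemma}\label{lem:bdy}
Let $\beta$ be tangential with $|\beta|\le m-1$. Then $\|\D^\beta\varphi\|_{H^{5/2}}\prec X$. If in addition $\beta_0\le m-3$, then $\|\D^\beta\p_Nq\|_{H^{1/2}(\Si)}\prec X$.
\end{lemma}

\begin{proof}
The first bound is trivial for $\beta=0$. Otherwise it is the elliptic estimate for the second equation in \eqref{bc}, since $\|\D^\beta q\|_{H^1(\Om)}+\|r^\beta\|_{H^2}\prec X$ and $\|\fa-I\|_{H^3}\prec1$.

On $\Si$ we have $N\cdot D_tv=D_t\p_t\varphi-v\cdot D_tN$ and $N\cdot(h\cdot\nabla)H=-H\cdot(h\cdot\nabla)N$. So \eqref{id2} reduces there to $\p_Nq=c\,\tp^2\varphi$. The function $\D^\beta\tp^2\varphi$ either has order at most $m$ or contains two spatial derivatives. Hence $c\,\D^\beta\tp^2\varphi$ is bounded in $H^{1/2}(\Si)$. The commutator $[\D^\beta,c]\tp^2\varphi$ is bounded in $H^1(\{0<x_1<1\})$. Indeed, if the extra derivative falls on $c$, we argue as for $C_2$ above, and if it falls on $\varphi$, we use \eqref{prod}.
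\end{proof}

We now derive three families of energy inequalities.

\step{Tangential derivatives.}
For tangential $\beta$ with $1\le|\beta|\le m$ let $V^\beta:=V[\D^\beta W,\D^\beta\varphi]$. By \eqref{goodtrace} and \eqref{bc}, it solves \eqref{LP} with
\[
\psi=\D^\beta\varphi,\qquad\mathfrak b=v',\qquad\mathfrak c=\p_1q,\qquad g=-\psi\,\p_1w,\qquad r=r^\beta.
\]
Lemma \ref{lem:source} and \eqref{alinhac} give $\|LV^\beta\|\prec X$. By \eqref{emb1}, $\|\p_1U\|_{H^{5/4}(\Si)}+\|\p_t\p_1q\|_{L^2(\Si)}\prec1$, and functions in $H^{5/4}(\R^2)$ are multipliers of $H^1(\R^2)$. Lemma \ref{lem:lin} therefore provides functionals $\mathsf E^\beta$ with
\begin{equation}\label{en1}
\ddt\mathsf E^\beta\prec X^2.
\end{equation}

\step{One normal derivative.}
For horizontal $\gamma$ with $|\gamma|\le m-1$ let
\[
\cV^\gamma:=J\p_1\D^\gamma W-\sum_{i=2,3}\mathsf k_iV^{\gamma+e_i}.
\]
The operator $J^{\mathsf T}LJ-\bL$ is multiplication by $c\,\tp\Dx\varphi$, so $\|L\cV^\gamma\|\prec X$. On $\Si$,
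\begin{align}
\cV^\gamma_q&=\D^\gamma\p_Nq+[\D^\gamma,\mathsf k]\cdot\Dx q+\p_1q\ \mathsf k\cdot\Dx\D^\gamma\varphi,\label{Vq}\\
\cV^\gamma_v\cdot N&=\D^\gamma\p_1w-\mathsf k\cdot(D_t-\p_1w)\Dx\D^\gamma\varphi.\nonumber
\end{align}
The three terms in \eqref{Vq} are $\prec X$ in $H^{1/2}(\Si)$, $H^1(\Om)$, and $H^1(\Si)$, respectively. By Lemma \ref{lem:gain}, $\|\p_1w\|_{H^{m-3/2}(\Si)}\prec X$, whence $\|\cV_v^\gamma\cdot N\|_{H^{-1/2}(\Si)}\prec X$. Now \eqref{flux} gives
\begin{equation}\label{en2}
\ddt\int_\Om A_0\cV^\gamma\cdot\cV^\gamma\prec X^2.
\end{equation}

\step{Weighted normal derivatives.}
Let $j_0:=3$ if $\kappa=0$, and $j_0:=4$ if $\kappa>0$. Put $\varpi_j:=\sigma$ for $1\le j<j_0$ and $\varpi_j:=\omega_{j-1}$ for $j\ge j_0$. Then $\varpi_j\le\omega_{j-1}$ and $\varpi_j(0)=0$. For $|\alpha|=m$ and $\alpha_1=j\ge1$, Lemma \ref{lem:source} and $|\bA_1|\prec\sigma$ yield
\[
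\ddt\int_\Om\varpi_j^2\,\bA_0\D^\alpha W\cdot\D^\alpha W\prec X^2+\int_\Om|(\varpi_j^2)'|\,|\D^\alpha w|\,|\D^\alpha q|.
\]
For $j\ge j_0$,
\[
|(\varpi_j^2)'|\lesssim\sigma^{(2j-5)/3-2\kappa}=\omega_{j-2}\,\omega_{j-3},
\]
so the last integral is at most $C\|\p_1^2w\|_{m-2}\|\p_1^3q\|_{m-3}$. The same bound holds for $j=3<j_0$, since $\sigma\le\omega_1\omega_0$. For $j=1,2$ we have $\sigma\le\omega_{j-1}^2$. By Lemma \ref{lem:gain}, in every case
\begin{equation}\label{en3}
\ddt\int_\Om\varpi_j^2\,\bA_0\D^\alpha W\cdot\D^\alpha W\prec X^2.
\end{equation}

\subsection{Estimate of a Fractional Normal Derivative}

The following result is needed only for $\kappa>0$.

\begin{proposition}\label{pro:frac}
Let $m\ge5$ and $0<\delta<\frac12$. Suppose that a smooth solution has values in a compact set $\cK'\subset\mathcal O$ and satisfies $X_m\le K$ on $[0,T]$ with $\kappa=0$. Then
\[
\sup_{[0,T]}\big\|\langle\Dx\rangle^{m-1-\delta}\p_1W\big\|_{H^\delta(\R_+;L^2_{x'})}\le C(K,M_m,\cK',T,\delta).
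\]
\end{proposition}

\begin{proof}
We interpolate two estimates for an auxiliary problem and apply the result to $\cV^\gamma$. Fix $\chi\in C_0^\infty(\R)$ equal to $1$ near $0$.

\step{An interpolation space.}
Let $\mathcal D$ be $\Om$ or $\Om_T$, and let $y$ denote its variables other than $x_1$. Define $H^1_\co(\mathcal D)$ by $F,\sigma\p_1F,\nabla_yF\in L^2$. Let $H^1_\Si$ consist of the functions in $H^1$ that vanish at $x_1=0$. We claim that
\begin{equation}\label{Xspace}
\cX(\mathcal D):=(H^1_\co,H^1)_{\delta,2}=(H^1_\co,H^1_\Si)_{\delta,2}.
\end{equation}
We may extend functions to all $t\in\R$. The trace $g$ of $F\in H^1$ satisfies $\|g\|_{H^{1/2}}^2\lesssim\|F\|_{H^1_\co}\|F\|_{H^1}$. For $0<\tau\le1$ let $F_\tau:=\chi(x_1\langle\nabla_y\rangle/\tau)g$. Then $F-F_\tau\in H^1_\Si$ and
\[
\|F_\tau\|_{H^1_\co}+\tau\|F_\tau\|_{H^1}\lesssim\tau^{1/2}\|g\|_{H^{1/2}}.
\]
Use this splitting when $\tau\|F\|_{H^1}\le\|F\|_{H^1_\co}$, and the trivial one otherwise. The $K$-functional of $F$ for the couple $(H^1_\co,H^1_\Si)$ is then at most $C(\tau\|F\|_{H^1_\co}\|F\|_{H^1})^{1/2}$. Hence $(H^1_\co,H^1)_{1/2,1}\subset(H^1_\co,H^1_\Si)_{1/2,\infty}$, and \eqref{Xspace} follows from the reiteration theorem \cite[\S3.5]{BL}.

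By interpolation, Lipschitz functions are multipliers of $\cX$, and
\begin{equation}\label{Xemb}
\|\langle\Dx\rangle^{1-\delta}F\|_{H^\delta(\R_+;L^2_{x'})}\lesssim\|F\|_{\cX(\Om)}.
\end{equation}

\step{An auxiliary problem.}
Let $O(\Dx\varphi)$ be a smooth orthogonal matrix with first column $N/|N|$, and let $\mathbf O:=\operatorname{diag}(1,O,O,1)$. The principal part of $\mathbf O^{\mathsf T}L\mathbf O$ is
\[
\widehat L=\widehat A_0D_t+B(h\cdot\nabla)+|N|E_1\p_N+E_2\mathsf X_2+E_3\mathsf X_3.
\]
The vector fields $\mathsf X_2,\mathsf X_3$ are combinations of $\p_2,\p_3$. The matrix $\widehat A_0$ is $A_0$ with $H$ replaced by $O^{\mathsf T}H$, whose first component vanishes on $\Si$. For large $\lambda$ consider
\begin{equation}\label{aux}
(\widehat L+\lambda\widehat A_0)F=f,\qquad F_q|_\Si=0,\qquad F|_{t=0}=F_0.
\end{equation}
This symmetric problem has smooth coefficients, a boundary matrix of constant rank on $\Si$, and a maximal nonnegative boundary condition. It is therefore well-posed in $L^2$, and smooth compatible data give smooth solutions \cite{G,S96}. We claim that
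\begin{equation}\label{auxest}
\|F(t)\|_{\mathcal Z(\Om)}+\lambda^{1/2}\|F\|_{\mathcal Z(\Om_T)}\le C\|f\|_{\mathcal Y(\Om_T)}+C(\lambda)\|F_0\|_{H^1_\Si\times H^1\times\mathcal Y(\Om)^6},
\end{equation}
with $C$ independent of $\lambda$, for $(\mathcal Y,\mathcal Z)=(H^1_\co,H^1_\co)$ and for $(\mathcal Y,\mathcal Z)=(H^1_\Si,H^1)$. We may assume $F$ smooth. Indeed, smooth data are dense, and the compatibility conditions of positive order can be achieved by corrections of $F_{0,\nc}$ that are small in $H^1$, as in the proof of Lemma \ref{lem:approx}.

The $L^2$ estimate gives $\lambda\|F\|_{L^2(\Om_T)}\lesssim\|f\|_{L^2(\Om_T)}+\lambda^{1/2}\|F_0\|$. Apply $\tp$ and $\sigma\p_1$ to \eqref{aux}; they preserve the boundary condition. We have $|\tp u_1|+|\tp h_1|\le C\sigma$, and $E_1\p_1F$ can be taken from the equations. So the commutators are bounded pointwise by $C(|\tp F|+|\sigma\p_1F|+\lambda|F|+|f|)$. The value $\p_tF(0)$ is also given by the equations. The $L^2$ estimate now proves the first case.

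In the second case, restrict to $\Si$ the rows of \eqref{aux} belonging to $F_{v_2},F_{v_3},F_{H_2},F_{H_3},F_S$. They form a homogeneous symmetric hyperbolic system for these five traces, with zero data. Hence these traces vanish, and the first row gives $\p_NF_{v_1}=0$ on $\Si$. Thus the energy identity for $\p_NF$ has no boundary term. Together with the first case, this proves the second.

By \eqref{Xspace}, the estimate \eqref{auxest} also holds with $\mathcal Y=\mathcal Z=\cX$.

\step{The source terms.}
From now on $\gamma$ and $\gamma'$ are horizontal, of length at most $m-2$. Note that $\cV^\gamma-J\p_1\D^\gamma W$ is bounded in $H^1(\Om_T)$. We claim that
\begin{equation}\label{Vsystem}
L\cV^\gamma=\sum_{\gamma'}b_{\gamma\gamma'}\cV^{\gamma'}+f^\gamma,\qquad\|b_{\gamma\gamma'}\|_{W^{1,\infty}}+\|f^\gamma\|_{H^1(\Om_T)}\le C.
\end{equation}
By \eqref{alinhac}, \eqref{src1}, and \eqref{src2}, apart from Lipschitz multiples of the $V^{\gamma+e_i}$ there are two types of terms.

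A term of the first type is a coefficient times a product of tangential derivatives of $\D W$, $\tp\varphi$, and $\tp\Dx\varphi$, of total order at most $m-2$. Lemma \ref{lem:emb} gives $\|\D^2W\|_{m-3}\le C$, and $m-3\ge2$. If every factor has order at most $m-3$, the term is in $H^1(\Om_T)$ by Lemma \ref{lem:prod}. If one factor has order $m-2$, the others are Lipschitz. That factor is in $H^1$ unless it is $\p_1\D^{\gamma'}W$, which is allowed in \eqref{Vsystem}, or $\p_t\p_1\D^{\gamma'}W$ with $|\gamma'|=m-3$.

A term of the second type is $\D^\mu\bA_1\,\p_1^2\D^{\gamma-\mu}W$ with $\mu\ne0$. It is in $H^1(\Om_T)$. The only new product in its gradient is $(\sigma^{-1}\D^\mu\bA_1)(\sigma\D\p_1^2\D^{\gamma-\mu}W)$. We estimate it in $L^\infty\times L^2$ if $|\mu|=1$, and otherwise in $L^4\times L^4$ by Hardy's inequality and \eqref{emb1}.

It remains to treat $\p_t\p_1\D^{\gamma'}W$ with $|\gamma'|=m-3$. Its first two components are in $H^1(\Om_T)$ by Lemma \ref{lem:gain}. The last six rows of \eqref{Weq} express $\p_tW_{\rm c}$ through $\p_tW_\nc$, $\Dx W$, $\bA_1\p_1W$, and $G$. Applying $\p_1\D^{\gamma'}$ to that expression produces only terms of the kinds already treated. This proves \eqref{Vsystem}.

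\step{Conclusion.}
The last two terms of \eqref{Vq}, regarded as functions in $\Om_T$, are bounded in $H^2(\Om_T)$ by Lemmas \ref{lem:gain} and \ref{lem:prod}. Since $m-3\ge2$, Lemma \ref{lem:bdy} bounds $\p_t^j\D^\gamma\p_Nq$ in $H^{3/2-j}(\Si)$ for $j\le2$. So $\chi(x_1\langle\Dx\rangle)$ lifts the first term to $H^2(\Om_T)$. Hence $\cV_q^\gamma|_\Si$ has an extension $Q^\gamma$ bounded in $H^2(\Om_T)$.

The functions
\[
F^\gamma:=\mathrm e^{-\lambda t}\big(\mathbf O^{\mathsf T}\cV^\gamma-(Q^\gamma,0,\dots,0)^{\mathsf T}\big)
\]
solve \eqref{aux}. Their initial values are bounded in $H^1(\Om)$, and their sources are bounded in $\cX(\Om_T)$ by $C\sum_{\gamma'}\|F^{\gamma'}\|_{\cX(\Om_T)}+C(\lambda)$. For large $\lambda$ the sum is absorbed by the left side of \eqref{auxest}. Thus $\p_1\D^\gamma W(t)$ is bounded in $\cX(\Om)$, and \eqref{Xemb} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apriori}}

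Let $\cE$ be the sum of $X_{m-1}^2$ and the functionals in \eqref{en1}, \eqref{en2}, and \eqref{en3}. Then
\begin{equation}\label{dE}
\ddt\cE\prec X^2.
\end{equation}
To recover $X$ from $\cE$, put
\[
\cA:=\begin{cases}X_2+\|\D W\|_{L^\infty}+\|\D^2W\|+\|\tp^2\varphi\|_{L^\infty}&\text{if }m=3,\\X_{m-1}&\text{if }m\ge4.\end{cases}
\]
Let $\mathcal B$ be the norm in Proposition \ref{pro:frac} with $\delta=3\kappa$ if $\kappa>0$, and let $\mathcal B:=0$ if $\kappa=0$. Call a quantity {\it controlled} if it is at most $C(\sup\cA)(1+\cE^{1/2}+\mathcal B)$. The constant $K_0$ of Lemma \ref{lem:lin} depends only on $\sup\cA$ and the range of $U$. We claim that
\begin{equation}\label{control}
X\ \text{ is controlled.}
\end{equation}

The norm $|(\varphi,\Dx\varphi)|_m$ is controlled by the $\mathsf E^\beta$. So are the tangential derivatives of $W$, by \eqref{good} and $\|\p_1U\|_{L^2_{x_1}L^4_{x'}}+\|v'\|_{L^2_{x_1}L^\infty_{x'}}\le C(\cA)$. Next,
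\begin{equation}\label{lower}
\|\omega_{(\alpha_1-1)_+}\bL\D^\alpha W\|\quad\text{is controlled for }|\alpha|=m-1.
\end{equation}
For $m\ge4$ this follows from Lemma \ref{lem:source} at level $m-1$ and from \eqref{Nprime}. For $m=3$, each term of $\D^\alpha G-[\D^\alpha,\bL]W$ is a function bounded by $C(\cA)$ times one of
\[
v',\qquad\D W,\qquad\D^2W,\qquad(v',\D W)\,\tp^3\varphi,\qquad v'\,\tp^3\Dx\varphi,
\]
and all of these are controlled in $L^2$.

Now let $|\alpha|=m$ and $\alpha_1=j\ge1$. We must control $\|\omega_{j-1}\D^\alpha W\|$. For $j\ge j_0$ it is part of $\cE$. For $j<j_0$ we use induction on $j$ and, for fixed $j$, on $\alpha_0$.

Suppose $\alpha_0=0$. If $j=1$, use $\cV^{\alpha-e_1}$. If $j\ge2$, apply Lemma \ref{lem:int} to the Fourier transform of $\p_1W$ in $x'$, with $i=j-1$, $k=j_0-1$, and $\lambda=\langle\xi'\rangle$. Multiply by $\lambda^{m-j_0}$ and take the $L^2$ norm in $\xi'$. The last term of the lemma gives the case $j=1$ if $\kappa=0$, and $\mathcal B$ if $\kappa>0$.

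Suppose $\alpha_0\ge1$. The first two rows of $\bL\D^{\alpha-e_1}W$ express $\D^\alpha W_\nc$ through \eqref{lower}, $\tp\D^{\alpha-e_1}W$, and $\sigma\D^\alpha W$. The last six rows of $\bL\D^{\alpha-e_0}W$ then express $\D^\alpha W_{\rm c}$ through \eqref{lower}, $\D^\alpha W_\nc$, $\Dx\D^{\alpha-e_0}W$, and $\sigma\p_1\D^{\alpha-e_0}W$. The terms carrying $\sigma$ are bounded by $\cE^{1/2}$, and the others by induction. This proves \eqref{control}.

Take $m=3$ and $\kappa=0$. Applying \eqref{emb2} to $\D W(t)-\D W(0)$, and interpolating between $L^2$ and $H^2$ for $\tp^2\varphi$, we obtain
\[
\cA(t)+\|W(t)-W(0)\|_{L^\infty}\le\cA(0)+Ct^{1/8}\sup_{[0,t]}X_3\qquad(t\le1).
\]
Also $\|U(t)-U_0\|_{L^\infty}\le t\,C(\sup X_3)$. Suppose that $X_3\le2R$ on $[0,t]$, with $t$ small in terms of $R$ and $\cK$. Then $U$ stays in a fixed compact neighborhood of $\cK$ in $\mathcal O$, $\cA\le\cA(0)+1$, and $\cE\le\cE(0)+1$ by \eqref{dE}. So \eqref{control} gives $X_3\le C(M_3,\cK)$, with a constant independent of $R$. Choose $R$ to be this constant. A continuity argument yields $T_0$ and the estimate for $m=3$.

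For $\kappa=0$ and $m\ge4$, \eqref{dE} and \eqref{control} give $\ddt\cE\le C(\sup X_{m-1})(1+\cE)$. Gr\"onwall's inequality and induction on $m$ give the estimate. For $\kappa>0$ and $m\ge5$, both $X_{m-1}$ and $\mathcal B$ are bounded by the case $\kappa=0$, thanks to Lemma \ref{lem:emb} and Proposition \ref{pro:frac}. Gr\"onwall's inequality applies again. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first treat smooth data and then approximate. The uniqueness proof in \S\ref{sec:unique} does not depend on the existence proof, and we use its conclusion freely.

\subsection{Smooth Solutions}

We need the existence part of \cite[Theorem 1.1]{TW}. Let $m\ge20$, and let $(\tU_0,\varphi_0)\in H^{m+3/2}\times H^{m+2}$ satisfy the hyperbolicity condition, the constraints, and the compatibility conditions up to order $m$. Then on some time interval there is a solution with $\tU\in H^{\lfloor(m-9)/2\rfloor}$ and $(\varphi,\Dx\varphi)\in H^{m-9}$. The constraints are propagated \cite[Appendix A]{T09}.

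In \cite{TW} the boundary is straightened with a cut-off. After a dilation making $\|\varphi_0\|_{L^\infty}\le\frac14$, those coordinates agree with ours near $\Si$ and differ from them by a diffeomorphism as regular as $\varphi$. The time interval in the quoted statement may depend on $m$, so the following proposition requires an argument.

\begin{proposition}\label{pro:smooth}
Data that are admissible of every order have a smooth solution on some time interval.
\end{proposition}

\begin{proof}
Take a solution with $(\tU,\varphi)\in H^{40}$ on $[0,T]$. By the quoted theorem and uniqueness, for every $k$ it is in $H^k$ on some interval $[0,T_k]$. We show that it is smooth on $[0,T']$ for every $T'<T$. Function spaces in this proof refer to all such intervals.

Put $Z:=(\p_t,\sigma\p_1,\p_2,\p_3)$, and define $H^k_\co$ by $Z^\alpha F\in L^2$ for $|\alpha|\le k$. The letter $b$ denotes functions whose derivatives up to order $20$ are bounded. When $b$ multiplies a function of $(t,x')$ in an interior equation, these derivatives also belong to $L^2_{x_1}L^\infty_{t,x'}$. We extend such functions to $t\in\R$.

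\step{The differentiated problem.}
Assume $W-\bar U\in H^k_\co$ and $(\varphi,\Dx\varphi)\in H^k$ for some $k\ge38$. We shall prove the same for $k+1$. For $|\alpha|=k+1$ consider the distributions $\varXi_\alpha:=Z^\alpha W$ and $\psi_\alpha:=Z^\alpha\varphi$. Collect them as $\varXi:=(\varXi_\alpha)$ and $\varTheta:=(\psi_\alpha,\Dx\psi_\alpha)$. We claim that
\begin{equation}\label{reg1}
\cN'(\varXi_\alpha,\psi_\alpha)=b\varXi+b\varTheta+F_\alpha,\qquad F_\alpha\in L^2.
\end{equation}
The identities $\p_1(\rho u_1)=-\p_t\rho-\Dx\cdot(\rho v')$ and $\p_1h_1=-\Dx\cdot H'$, with Hardy's inequality, show that $u_1/\sigma$, $h_1/\sigma$, and $\bA_1/\sigma$ are in $H^{k-1}_\co$ uniformly on slabs. Apply $Z^\alpha$ to \eqref{Weq}. In $Z^\mu\bA_1\,Z^{\alpha-\mu}\p_1W$, the second factor is of type $b$ when $|\mu|\ge k$. When $|\mu|<k$, we move a factor $\sigma$ from the first factor to the second. The commutator $[Z^\alpha,E_1\p_1]W$ is a combination of $Z^\mu(E_1\p_1W)$ with $|\mu|\le k$, which we rewrite by \eqref{Weq}. Every derivative not yet known to be in $L^2$ now has a coefficient of type $b$. The remaining products are in $L^2$ by the Gagliardo--Nirenberg inequalities for the fields $Z$. This proves \eqref{reg1}.

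For $\alpha_1=0$ we also have \eqref{bc}, with $r^\alpha\in L^2$ and $\tp r^\alpha-b\varTheta\in L^2$. For $\alpha_1>0$, both $\psi_\alpha$ and the trace of $\varXi_{\alpha,\nc}$ vanish.

\step{Regularization.}
We use the classical mollification argument of Friedrichs and H\"ormander. Let $\cJ:=(1-\varepsilon^2\sum_iZ_i^2)^{-2}$. This is a convolution in $(t,y,x')$, where $\mathrm dy=\mathrm dx_1/\sigma$, and it commutes with $Z$ and with traces. Let $\|\cdot\|_\vartheta$ be the $L^2$ norm over all times of a function multiplied by
\[
\vartheta(t):=\mathrm e^{-\lambda t}\big(\varepsilon+(T'-t)_+\big).
\]
Over a distance $d$ in $(t,y,x')$, the weights $\vartheta\sigma^{1/2}$ and $\vartheta\sigma^{3/2}$ change by a factor of at most $(1+d/\varepsilon)\mathrm e^{(\lambda+C)d}$. The kernel of $\cJ$ decays exponentially at the scale $\varepsilon$. Hence, for $\varepsilon\le\varepsilon_0(\lambda)$, the operators $\cJ(\varepsilon Z)^\mu$ with $|\mu|\le4$ are bounded for $\|\cdot\|_\vartheta$ and for $\|\sigma\,\cdot\|_\vartheta$, uniformly in $\varepsilon$ and $\lambda$.

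Commuting $b$ and $\p_1$ with the differential operator $\cJ^{-1}$ gives
\begin{equation}\label{reg2}
[\cJ,b]=\varepsilon\mathcal R\cJ,\qquad\cJ\p_1=(1+\varepsilon\mathcal R)\p_1\cJ,
\end{equation}
where $\mathcal R$ stands for sums of operators $\cJ(\varepsilon Z)^\mu b_\mu$ with $|\mu|\le3$ and Lipschitz $b_\mu$. The operators $\mathcal R$, $\varepsilon\mathcal RZ$, and $\varepsilon Z\mathcal R$ are uniformly bounded.

Choose $\chi\in C_0^\infty(0,T)$ equal to $1$ on $[t_0,T']$, where $0<t_0<\min\{T',T_{k+3}\}$. Put
\[
(\varXi^\varepsilon,\varTheta^\varepsilon):=\cJ\chi(\varXi,\varTheta),\qquad Q:=\|\varXi^\varepsilon\|_\vartheta+\|\varTheta^\varepsilon\|_\vartheta<\infty.
\]
Terms containing $\chi'$ are bounded by $C(\lambda)$. Indeed, for $t<t_0$ the solution is already regular. For $t>T'$ we have $\vartheta\le\varepsilon$, which pays for the one missing derivative.

Multiply \eqref{reg1} by $\chi$ and apply $\cJ$. The first identity in \eqref{reg2} handles all terms except $E_1\p_1$. It also shows that $\cJ E_1\p_1(\chi\varXi_\alpha)=bZ(\varXi^\varepsilon,\varTheta^\varepsilon)$ up to an error of norm $CQ+C(\lambda)$. Hence $\p_1\cJ-\cJ\p_1=-\varepsilon(1+\varepsilon\mathcal R)^{-1}\mathcal R\cJ\p_1$ contributes an error of the same size. Thus
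\[
\|\cN'(\varXi_\alpha^\varepsilon,\psi_\alpha^\varepsilon)\|_\vartheta\le CQ+C(\lambda).
\]
The boundary conditions \eqref{bc} hold for the regularized functions, with the extra term $-\cJ\chi'\psi_\alpha$ in the first and with $r^\varepsilon:=[\cJ,\fa]\chi\Dx\psi_\alpha+\cJ\chi r^\alpha$ in the second. Moreover, $\|(r^\varepsilon,\tp r^\varepsilon)\|_\vartheta\le CQ+C(\lambda)$.

Apply Lemma \ref{lem:lin} to $V[\varXi_\alpha^\varepsilon,\psi_\alpha^\varepsilon]$ and multiply by $\vartheta^2$. Integrate over a compact subinterval of $(0,T)$ that contains $\operatorname{supp}\chi$ in its interior. The contributions of the endpoints and of all other times are exponentially small in $1/\varepsilon$. Since $\vartheta'\le-\lambda\vartheta$, we obtain
\[
\lambda Q^2\le CQ^2+C(\lambda).
\]
Fix $\lambda$ large and let $\varepsilon\to0$. Since $T'<T$ is arbitrary, $(\varXi,\varTheta)\in L^2$. By induction, $W-\bar U\in H^\infty_\co$ and $\varphi\in H^\infty$.

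\step{Normal derivatives.}
Suppose $\p_1^i(W-\bar U)\in H^\infty_\co$ for $i<j$. The first two rows of \eqref{Weq} give $\p_1^jW_\nc\in H^\infty_\co$. The last six rows, differentiated $j$ times, form a linear symmetric hyperbolic system for $F:=\p_1^jW_{\rm c}$ that involves only the fields $Z$. Its source is in $H^\infty_\co$. Its coefficients are bounded and, up to constants, lie in $H^\infty_\co$ uniformly on slabs. For $j=1$ this uses that $\p_1\bA_1$ is expressed through $\p_1w$, $\p_1h_1$, $u_1/\sigma$, and $\sigma\p_1W$.

The function $F_\eta:=\sigma^j(\sigma+\eta)^{-j}F$ lies in $H^\infty_\co$. It solves a system of the same kind, uniformly in $\eta\in(0,1)$. No boundary terms occur, so the usual energy estimates bound $F_\eta$ in each $H^k_\co$ uniformly in $\eta$. For $j\le2$ one uses Moser's inequalities and $F\in L^\infty$. For $j\ge3$ all conormal derivatives of the coefficients are bounded. Letting $\eta\to0$ completes the induction on $j$.
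\end{proof}

\subsection{Proof of Existence}

The next lemma follows the method of {\sc Rauch--Massey} \cite{RM}, adapted to the constraints and the nonlinear boundary condition.

\begin{lemma}\label{lem:approx}
Data admissible of order $m$ are limits, in all the norms occurring in $M_m$, of data admissible of every order.
\end{lemma}

\begin{proof}
Choose $\varphi^n_{(j)}\in H^\infty$ converging to $\varphi_{(j)}$ in the required norms for $j\le m$, and put $\varphi^n_{(j)}:=0$ for $j>m$. Let $\chi\in C_0^\infty(\R)$ equal $1$ near $0$. The field
\[
h|_{t=0}-\bar H-\big((\chi(x_1)-1)\bar H'\cdot\Dx\varphi_0,\ -\chi'(x_1)\varphi_0\bar H'\big)
\]
lies in $H^m(\Om)$, is divergence free, and is tangent to $\Si$. The Helmholtz projection of the half-space is bounded on every $H^k$, so this field is a limit of $H^\infty$ fields with the same properties. Reversing the formula with $\varphi^n_{(0)}$ gives $H_0^n\to H_0$ satisfying \eqref{NPc}. Approximate the other components of $\tU_0$ by arbitrary $H^\infty$ functions.

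Compute the formal derivatives $W^n_{(j)}$ from the interior equations and the chosen $\varphi^n_{(j)}$. We correct $(q_0^n,v_{1,0}^n)$ successively for $j=0,1,\dots$ so that
\begin{equation}\label{target}
W^n_{(j),\nc}\big|_\Si=\big(\fs\,\p_t^j\Dx\cdot\mathfrak f(\Dx\varphi^n)|_{t=0},\ \varphi^n_{(j+1)}\big).
\end{equation}
After the step $j=0$ we have $\bA_1=0$ on $\Si$. Consider a correction whose normal derivatives of order less than $j$ vanish on $\Si$ and whose $j$th normal derivative is $d_j$. It leaves the earlier conditions intact and changes the left side of \eqref{target} by $\mathsf M^jd_j$. Here $\mathsf M$ is the upper $2\times2$ block of $-\bA_0^{-1}E_1$, which is invertible because $\bA_0^{-1}$ is positive definite. This determines $d_j\in H^\infty$.

For $j\le m-1$, both sides of \eqref{target} have the same limit in $H^{m-j-1/2}$ before the correction. By the inverse trace theorem the correction can be chosen in $H^\infty$ and tending to zero in $H^m$. For $j\ge m$ take $x_1^j\chi(x_1/\varepsilon_j)d_j/j!$, with $\varepsilon_j$ so small that its $H^j$ norm is at most $2^{-j}/n$. The sum of the corrections converges in $H^\infty$, and \eqref{target} holds for every $j$.
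\end{proof}

\noindent{\bf Proof of the existence part of Theorem \ref{thm:main}.}\quad
Suppose first that the data are admissible of every order. Let $[0,T^*)$ be the maximal interval of the smooth solution. If $T^*\le T_0$, then Theorem \ref{thm:apriori} and Lemma \ref{lem:emb} bound all its Sobolev norms. The solution then extends smoothly to $T^*$, and Proposition \ref{pro:smooth} continues it further. Hence $T^*>T_0$.

General data are approximated by Lemma \ref{lem:approx}. The corresponding smooth solutions exist on a common interval $[0,T]$ with $T=T(M_3,\cK)$. They satisfy the bounds of Theorem \ref{thm:apriori} and Lemma \ref{lem:bdy} uniformly, and $(U,\tp\varphi)$ is uniformly Lipschitz. A subsequence converges locally uniformly, and weakly-$*$ in the above norms, to a solution of \eqref{NP}. This solution satisfies \eqref{main}.

Finally, \eqref{emb1} applied to $\D U$ with $n=m-1$ gives Sobolev regularity of order
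\[
1+\tfrac23(m-1)+\kappa=\tfrac{2m+1}3+\kappa
\]
in $x_1$, while the order in $(t,x')$ is $m$. Here $\kappa=0$ is always allowed, and every $\kappa<\frac16$ is allowed if $m\ge5$. \qed

\subsection{Proof of Uniqueness}\label{sec:unique}

Let $(U,\varphi)$ and $(\mathring U,\mathring\varphi)$ be two solutions in the stated class. Put $\psi:=\varphi-\mathring\varphi$ and $V:=U-\mathring U-\psi\,\p_1\mathring U$. Writing $L=L(U,\varphi)$, we compute
\[
LV=\big(L(\mathring U,\mathring\varphi)-L(U,\mathring\varphi)\big)\mathring U-\psi\,L\p_1\mathring U.
\]
By \eqref{emb2}, $\D\mathring U$ is bounded and $\D\p_1\mathring U\in L^2_{x_1}L^4_{x'}$. Hence $V\in H^1(\Om_T)$ and $\|LV\|\le C(\|V\|+\|\psi\|_{H^1})$. The boundary conditions in \eqref{LP} hold with
\[
\fa=\int_0^1\mathfrak f'(\Dx\mathring\varphi+\tau\Dx\psi)\dd\tau,\quad\mathfrak b=\mathring v',\quad\mathfrak c=\p_1\mathring q,\quad g=-\psi\,\p_1\mathring v\cdot N,\quad r=0.
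\]
As in the proof of \eqref{en1}, Lemma \ref{lem:lin} applies and $\|g\|_{H^1}\le C\|\psi\|_{H^1}$. Gr\"onwall's inequality gives
\[
\|(U-\mathring U)(t)\|+\|\psi(t)\|_{H^1}\le C\big(\|(U-\mathring U)(0)\|+\|\psi(0)\|_{H^1}\big).
\]
This proves uniqueness and completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

After a rotation, $\bar H=(0,b,0)$ with $b>0$. Fix a small $\delta_0>0$. Let $\mathcal U$ be the set of data admissible of order $m$ with $\varphi_{(j)}=0$ for all $j\le m$ and $\|\tU_0\|_{H^m}\le\delta_0$. Their solutions exist on a common interval $[0,T]$ and satisfy \eqref{main} uniformly. We first prove norm inflation in $\mathcal U$ and then superpose.

\begin{proposition}\label{pro:inflation}
Let $s>\frac{2m}3+\frac12$ and $0<T'\le T$. There is a sequence in $\mathcal U$, with each $\tU_0$ compactly supported, such that $\|\tU_0\|_{H^m}\to0$ and $\|\tU\|_{L^2(0,T';H^s(\Om))}\to\infty$.
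\end{proposition}

\subsection{Slow Waves}

In this subsection $\rho$, $a$, and $\bar A_i:=A_i(\bar U)$ are evaluated at $\bar U$, and $c_A^2:=b^2/\rho$. For small $z$ let $\varGamma(z)>0$ be the analytic root of
\[
z\varGamma^4-(a^2+c_A^2)\varGamma^2+a^2c_A^2=0.
\]
Then $\varGamma(0)<c_A$ and $\varGamma'(0)>0$. With $z:=\xi_2^2/|\xi|^2$, define $\tau(\xi):=\xi_2\varGamma$ and a vector $r(\xi)$ by
\begin{gather*}
r_{v_2}=1,\qquad r_{H_2}=\frac{b(\varGamma^2-a^2)}{a^2\varGamma},\qquad r_q=\frac{\rho z\varGamma^3}{a^2},\qquad r_S=0,\\
r_{v_i}=\frac{\xi_i\,z\varGamma^4}{\xi_2\,a^2(\varGamma^2-c_A^2)},\qquad r_{H_i}=-\frac b\varGamma\,r_{v_i}\qquad(i=1,3).
\end{gather*}
The equation for $\varGamma$ gives $r_q-br_{H_2}=\rho\varGamma$ and $\xi\cdot r_v=\xi_2\varGamma^2/a^2$. From these identities one checks that $\sum_i\xi_i\bar A_ir=\tau\bar A_0r$.

Fix $0<\varepsilon<\frac12$, and for large $\lambda$ put
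\[
M:=\lambda^{3/2-\varepsilon},\qquad I:=[M,2M],\qquad\mathsf B:=\{\xi':|\xi'-(\lambda,0)|\le1\}.
\]
For $\xi\in I\times\mathsf B$ we have
\begin{equation}\label{symbols}
|r|\lesssim1,\qquad|r_{v_1}|\lesssim\lambda/M,\qquad|r_q|\lesssim(\lambda/M)^2,\qquad|\p_{\xi_1}\tau|\approx(\lambda/M)^3.
\end{equation}

\subsection{Proof of Proposition \ref{pro:inflation}}

\step{The data.}
Choose $\varrho\in C_0^\infty(\R^2)$ with $|\widehat\varrho|\ge1$ on the unit disc, and $\chi\in C_0^\infty(\R)$ equal to $1$ near $0$. Start from the perturbation whose only nonzero component is
\[
v_{2,0}:=A\,\lambda x_1\,\chi(\lambda x_1)\,\varrho(x')\cos(\lambda x_2),\qquad A:=\lambda^{1/2-m-\varepsilon/2}.
\]
Enforce \eqref{target}, with zero right side, for $j=1,\dots,m-1$ by adding terms $(\lambda x_1)^j\chi(\lambda x_1)d_j(x')$ to $(q_0,v_{1,0})$. The equations with $\varphi=0$ are invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. In the dilated variables, each $d_j$ is $O(A)$ with all its derivatives, by induction on $j$.

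Thus $|\nabla^k\tU_0|\lesssim A\lambda^k$ for every $k$, and $\tU_0$ is supported in $\{x_1\lesssim1/\lambda\}\times\operatorname{supp}\varrho$. It follows that $\|\tU_0\|_{H^m}\lesssim\lambda^{-\varepsilon/2}$ and $\|\tU_0\|\lesssim\lambda^{-m}$, and the data belong to $\mathcal U$. On $\Si$ we have $v_{1,0}=0$, and the condition $v_{1,(1)}=0$ reads $\p_1q_0=0$.

\step{Low norms.}
By \eqref{flux} with $V=\tU$ and by \eqref{NPb},
\[
\ddt\Big(\int_\Om A_0\tU\cdot\tU+2\fs\int_\Si(|N|-1)\Big)\lesssim\|\tU\|^2.
\]
So $\|\tU\|+|\Dx\varphi|_0\lesssim\lambda^{-m}$. Interpolation with the bound in $H^{(2m+1)/3}$ gives $\|\nabla U\|\lesssim\lambda^{-m+3/2}$. Consequently $\|\tU\|_{L^\infty_{x_1}L^2_{x'}}+|\tp\varphi|_0\lesssim\lambda^{-m+3/4}$.

Write \eqref{NPa} as $\bar A_0\p_t\tU+\sum_i\bar A_i\p_i\tU=Q$, where $|Q|\lesssim(|\tU|+|\tp\varphi|)|\nabla U|$. Since $m\ge3$,
\begin{equation}\label{Qbound}
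\|Q\|_{L^2_{x_1}L^1_{x'}}\lesssim\lambda^{-2m+9/4}\le\lambda^{-m-3/4}.
\end{equation}
Let $g$ be the Fourier transform in $x'$ of $v_1|_\Si=\p_t\varphi+v'\cdot\Dx\varphi$. The first term is bounded in $H^{m+1/2}$ by \eqref{main}. The second is $O(\lambda^{-2m+3/4})$ in $L^1$. Hence
\begin{equation}\label{gbound}
\|g(t)\|_{L^2(\mathsf B)}\lesssim\lambda^{-m-1/2}.
\end{equation}

\step{The slow component.}
Extend $\tU$ and $Q$ to $\R^3$, oddly in the $v_1$ and $H_1$ components and evenly in the others. The equations persist, except that the jump of $v_1$ adds $2v_1|_\Si\,\delta_{x_1=0}$ to the first row. So $F:=\bar A_0r\cdot\widehat{\tU}$ satisfies
\[
\p_tF+\mathrm i\tau F=r\cdot\widehat Q+2r_qg.
\]
On $I\times\mathsf B$, integration by parts in $x_1$ gives
\[
|\widehat v_{2,0}|\approx A\lambda M^{-2},\qquad|\widehat v_{1,0}|\lesssim A\lambda M^{-2},\qquad|\widehat q_0|\lesssim A\lambda^2M^{-3}.
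\]
By \eqref{symbols},
\[
|F(0,\xi)|\approx\varDelta M^{-1/2},\qquad\varDelta:=A\lambda M^{-3/2}=\lambda^{-m-3/4+\varepsilon}.
\]
By \eqref{Qbound}, $\|\widehat Q\|_{L^2(I\times\mathsf B)}\lesssim\lambda^{-\varepsilon}\varDelta$. For the boundary term, take $\tau$ as a variable in place of $\xi_1$ and use Plancherel's theorem, \eqref{symbols}, and \eqref{gbound}:
\[
\Big\|r_q\int_0^t\mathrm e^{\mathrm i\tau t'}g(t')\dd t'\Big\|_{L^2(I\times\mathsf B)}\lesssim\Big(\frac\lambda M\Big)^{2-3/2}\lambda^{-m-1/2}=\lambda^{-\varepsilon/2}\varDelta.
\]
Therefore, uniformly on $[0,T]$,
\begin{equation}\label{free}
\|F(t)-\mathrm e^{-\mathrm i\tau t}F(0)\|_{L^2(I\times\mathsf B)}=o(\varDelta).
\end{equation}

\step{The lower bound.}
The reflection itself creates slowly decaying Fourier tails, which we must separate from $F$. Fix an integer $n\ge s$. For $f\in H^s(\R_+)$, the Fourier transform of its odd or even extension lies within $CM^{-s}\|f\|_{H^s}$ of $\operatorname{span}\{\xi_1^{-1},\dots,\xi_1^{-n}\}$ in $L^2(I)$. This is Plancherel's theorem for the exponent $0$, follows by integration by parts for the exponent $n$, and holds for $s$ by interpolation.

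For each $\xi'\in\mathsf B$, let $\varPi$ be the orthogonal projection of $L^2(I)$ onto the span of the functions $(\bar A_0r)_i\,\xi_1^{-j}$ with $1\le i\le8$ and $1\le j\le n$. It does not depend on $t$, and
\begin{equation}\label{upper}
\|(1-\varPi)F(t)\|_{L^2(I\times\mathsf B)}\lesssim M^{-s}\|\tU(t)\|_{H^s(\Om)}.
\end{equation}
For a unit vector $\phi\in L^2(I)$, Plancherel's theorem in $t$ gives
\[
\int_\R\big|\langle\mathrm e^{-\mathrm i\tau t}F(0),\phi\rangle\big|^2\dd t\lesssim\frac{\sup|F(0)|^2}{\inf|\p_{\xi_1}\tau|}\lesssim\frac{\varDelta^2M^2}{\lambda^3}=\lambda^{-2\varepsilon}\varDelta^2.
\]
The rank of $\varPi$ is at most $8n$. By \eqref{free}, the norm of $\varPi F$ in $L^2((0,T')\times I\times\mathsf B)$ is therefore $o(\varDelta)$, whereas that of $F$ is comparable to $\sqrt{T'}\varDelta$. Now \eqref{upper} gives, for large $\lambda$,
\[
\|\tU\|_{L^2(0,T';H^s)}\gtrsim\sqrt{T'}\,M^s\varDelta=\sqrt{T'}\,\lambda^{(3/2-\varepsilon)s-m-3/4+\varepsilon}.
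\]
Since $\frac32s>m+\frac34$, the exponent is positive when $\varepsilon$ is small. \qed

\subsection{Superposition}

Let $s_n\downarrow\frac{2m}3+\frac12$ and $T_n\downarrow0$. For data in $\mathcal U$ put $\varPhi_n:=\|\tU\|_{L^2(0,T_n;H^{s_n})}\in[0,\infty]$. Suppose that data in $\mathcal U$ converge weakly in $H^m$ to an element of $\mathcal U$. By \eqref{main}, compactness, and uniqueness, their solutions converge locally uniformly to its solution. Hence each $\varPhi_n$ is weakly lower semicontinuous on $\mathcal U$.

We choose compactly supported perturbations $P_1,P_2,\dots$ inductively, with supports at mutual distance at least $1$, so that $S_n:=P_1+\dots+P_n$ satisfies $\varPhi_n(S_n)>n$. Admissibility with $\varphi_{(j)}=0$ is a local condition, so such sums remain in $\mathcal U$ as long as their norms are at most $\delta_0$.

Once $S_i$ is chosen, lower semicontinuity gives $\delta_i>0$ such that $\varPhi_i>i$ for all elements of $\mathcal U$ within distance $\delta_i$ of $S_i$ in $H^m$. By Proposition \ref{pro:inflation} there is a compactly supported $P\in\mathcal U$ with
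\[
\|P\|_{H^m}\le2^{-n}\min_{0\le i<n}\delta_i,\qquad\varPhi_n(P)>n.
\]
As $y\to\infty$ in $\R^2$, the data $P+S_{n-1}(x_1,x'+y)$ converge weakly to $P$. By lower semicontinuity and translation invariance, $P_n:=P(x_1,x'-y)$ has the required properties for large $|y|$.

The sum $\tU_0:=\sum_nP_n$ belongs to $\mathcal U$ and lies within $\delta_n$ of $S_n$ for every $n$. So its solution satisfies $\varPhi_n>n$ for all $n$. Given $s>\frac{2m}3+\frac12$ and $T'>0$, we have $s_n\le s$ and $T_n\le T'$ for large $n$. Hence $\|\tU\|_{L^2(0,T';H^s)}=\infty$. Since $\delta_0$ is arbitrarily small, Theorem \ref{thm:sharp} is proved. \qed

\end{document}
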